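\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Metaplectic Whittaker Functions\\ and Hodge Filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Casselman-Shalika formula expresses the spherical Whittaker function of a
split $p$-adic group through an irreducible character of the dual group. We
prove the corresponding statement for metaplectic covers, of any degree and any
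Cartan type. The characters are those of irreducible modules for the dual Lie
algebra whose highest weights need not be integral, and the powers of $q^{-1}$
record the Hodge filtrations of these modules. The Weyl group action of Chinta
and Gunnells is obtained by restricting Hodge modules on the flag variety to the
torus fixed points. The Iwahori Whittaker functions are Euler characteristics of
the same modules on Bott-Samelson varieties. As applications, we show that the
rational functions underlying Weyl group multiple Dirichlet series have
nonnegative coefficients, apart from explicit Gauss sums, and we determine
exactly where the Whittaker function vanishes when the Satake parameter comes
from an $\mathfrak{sl}_2$-triple.
\end{abstract}

\medbreak\noindent
Whittaker functions on a $p$-adic group are governed by the flag variety of the
dual group. For the spherical vector, this is the formula of Casselman and
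Shalika~\cite{CS} combined with the Borel-Weil theorem. Brubaker, Bump and
Licata~\cite{BBL} carried the relationship over to the Iwahori fixed vectors.
They obtained these Whittaker functions from a monomial by Demazure-Lusztig
operators, and found that the recursion follows the geometry of Schubert and
Bott-Samelson varieties. Mihalcea and Su~\cite{MS} then expressed the functions
as Euler characteristics of line bundles, twisted by motivic Chern classes.

The algebraic half of this theory extends to metaplectic covers. After the work
of Kazhdan and Patterson~\cite{KP}, Chinta and Gunnells~\cite{CG} found an
action of the Weyl group involving Gauss sums, and built Weyl group multiple
Dirichlet series from it. Chinta and Offen~\cite{CO} and McNamara~\cite{McN}
proved that the spherical Whittaker function is given by Weyl's character
formula with this action in place of the usual one. The corresponding Demazure
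operators were defined by Chinta, Gunnells and Pusk\'as~\cite{CGP}, and Patnaik
and Pusk\'as~\cite{PP} showed that they compute the Iwahori Whittaker functions.
To our knowledge, however, no representation of the dual Lie algebra was known
whose character these formulas compute, and no sheaf was known to take the place
of the line bundle. The purpose of this paper is to supply both.

Let $G$ be a split, simply connected, semisimple group over a nonarchimedean
local field with prime element $\varpi$ and residue cardinality $q\equiv1$
modulo $2n$. Put $v=q^{-1}$. Let $\Lambda$ be the cocharacter lattice and $W$
the Weyl group. We consider the $n$-fold cover defined by a $W$-invariant
integer valued quadratic form $Q$ on $\Lambda$. For each coroot $a$ put
$n_a=n/\gcd(n,Q(a))$. The vectors $\alpha=n_aa$ form a root system $\Delta$ with
Weyl group $W$. The complex semisimple Lie algebra $\fg$ with this root system is
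the dual Lie algebra of the cover. We write $\Lambda_0$ for the lattice spanned
by $\Delta$, and $\rho$ and $\rho_0$ for the half sums of the positive $\alpha$
and of the positive $a$.

Fix a dominant $\lambda\in\Lambda$. Let $\cW_\lambda$ be the value of the
spherical Whittaker function at $\varpi^\lambda$, regarded as a function of the
spectral parameter $z$ and normalized as in Section~\ref{prelim}. Put
\[ \mu=\lambda+\rho_0 . \]
As a weight of $\fg$, $\mu$ is regular and dominant. It is usually not integral,
because $\langle\mu,\alpha^\vee\rangle=\langle\mu,a^\vee\rangle/n_a$. Let
$\Delta_\mu$ consist of the roots $\alpha$ for which this number is an integer,
and let $W_\mu$ be the Weyl group of $\Delta_\mu$. The set
\[ W^\mu=\{u\in W\mid u\Delta_\mu^+\subseteq\Delta^+\} \]
is a set of representatives for $W/W_\mu$. For $u\in W^\mu$ let $L_u$ be the
irreducible $\fg$-module with highest weight $u\mu-\rho$. It is
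infinite-dimensional unless $\mu$ is integral.

By the theorem of Beilinson and Bernstein~\cite{BB}, $L_u$ is the space of
sections of an irreducible twisted $\mathcal{D}$-module $\cL_u$ on the flag
variety $X$ of $\fg$. Saito's theory gives $\cL_u$ a canonical filtration, the
Hodge filtration. Hence $L_u$ is filtered by finite-dimensional subspaces
$F_0\subseteq F_1\subseteq\cdots$, as in Schmid and Vilonen~\cite{SV}. We define
\[ \ch_vL_u=\sum_{k\geqslant0}v^k\ch(F_kL_u/F_{k-1}L_u). \]
Finally let
\[ g_u=\prod_{\alpha>0,\ u\alpha<0}g(\mu,\alpha), \]
where the $g(\mu,\alpha)$ are the Gauss sums defined in Section~\ref{prelim}.
Each of the $l(u)$ factors has absolute value $q^{-1/2}$.

\begin{theorem}\label{main}
For every dominant $\lambda$,
\[ \cW_\lambda=\prod_{\alpha\in\Delta^+}(1-vz^{-\alpha})\sum_{u\in W^\mu}g_u\,\ch_vL_u . \]
\end{theorem}

The summands are supported on different cosets of $\Lambda_0$, so each of them
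can be read off from $\cW_\lambda$. If $n=1$ there is one summand, it is
finite-dimensional, and its Hodge filtration has one step. The theorem is then
the Casselman-Shalika formula.

Suppose instead that $G=SL_2$ and that $y=\langle\mu,\alpha^\vee\rangle$ is not
an integer. There are two summands, both Verma modules. In $L_1$ the vector of
weight $\mu-\rho-j\alpha$ has Hodge degree $\max(0,j-\lfloor y\rfloor)$. In
$L_s$ the vector of weight $s\mu-\rho-j\alpha$ has Hodge degree $j$. Thus
\[ z^\rho\,\cW_\lambda=z^\mu+(1-v)\sum_{1\leqslant j<y}z^{\mu-j\alpha}+g(\mu,\alpha)z^{s\mu}, \]
and the terms on the right are those obtained by splitting the Jacquet integral
according to valuation.

The quotient of $\cW_\lambda$ by $\prod(1-vz^{-\alpha})$ is, after a change of
variables, the invariant rational function of~\cite{CG}. It is defined there by
an alternating sum. Theorem~\ref{main} shows that its coefficients are positive,
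apart from Gauss sums, and says which of them vanish.

\begin{theorem}\label{positive}
Expand $\cW_\lambda\prod_{\alpha>0}(1-vz^{-\alpha})^{-1}$ in powers of the
$z^{-\alpha}$. The coefficient of $z^\nu$ is zero unless
$\nu\in u\mu-\rho+\Lambda_0$ for some $u\in W^\mu$. In that case it is $g_u$
times a polynomial in $v$ with nonnegative integer coefficients. The value of
this polynomial at $v=1$ is
\[ \sum_{x\in W_\mu}\det(x)\,\mathcal{P}(ux\mu-\rho-\nu), \]
where $\mathcal{P}$ is the Kostant partition function of $\Delta$. In particular,
for every $q$ the coefficient is nonzero if and only if $\nu$ is a weight
of~$L_u$.
\end{theorem}

We will deduce Theorem~\ref{main} from a local statement, which also describes
the Iwahori Whittaker functions $\cW_{w,\lambda}$. The sheaves
$\gr_k\cL_u=F_k\cL_u/F_{k-1}\cL_u$ are coherent and equivariant for the maximal
torus, if rational characters are allowed. In equivariant K-theory we form the
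series
\[ \mathbb{L}_\lambda=\sum_{u\in W^\mu}g_u\sum_{k\geqslant0}v^k\,[\gr_k\cL_u] . \]
When $n=1$ this is the class of the Borel-Weil line bundle. Let $\star$ denote
the Chinta-Gunnells action and $\partial_w$ the metaplectic Demazure operator.
Let $X_w$ be the Schubert variety. For a reduced word $\mathfrak{w}$ of $w$, let
$Z_{\mathfrak{w}}$ be the Bott-Samelson variety and $D$ its boundary divisor.

\begin{theorem}\label{local}
The restriction of $\mathbb{L}_\lambda$ to the fixed point of $X$ indexed by
$x\in W$ is
\begin{equation}\label{fixed}
\mathbb{L}_\lambda|_x=x\star z^{\mu-\rho}.
\end{equation}
Consequently $\partial_wz^{\mu-\rho}=\chi(X_w,\mathbb{L}_\lambda)$, and
\[ \cW_{w,\lambda}=\sum_p(-v)^p\,\chi\Bigl(Z_{\mathfrak{w}},\
\textstyle\bigwedge^pT_{Z_{\mathfrak{w}}}(-\log D)\otimes\cO(-D)\otimes\mathbb{L}_\lambda\Bigr). \]
\end{theorem}

Thus the averaging formula of Chinta and Gunnells is an instance of the
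Atiyah-Bott fixed point formula, just as Weyl's formula is. If $\lambda$ is not
too close to the walls, we also obtain Demazure modules. The hypothesis in the
next theorem is empty when $n=1$.

\begin{theorem}\label{demazure}
Assume that $\langle\lambda,a^\vee\rangle\geqslant n_a-1$ for each simple
coroot $a$. Then for all $w\in W$, $u\in W^\mu$ and $k$, the sheaf
$F_k\cL_u|_{X_w}$ has no higher cohomology, and each of its sections extends
to~$X$. Hence $L_{u,w}=H^0(X_w,\cL_u|_{X_w})$ is a filtered quotient of $L_u$, and
\[ \partial_wz^{\mu-\rho}=\sum_{u\in W^\mu}g_u\,\ch_vL_{u,w}. \]
\end{theorem}

Our last result concerns the vanishing of Whittaker functions. Write
\[ K_u=\prod_{\alpha>0}(1-vz^{-\alpha})\,\ch_vL_u,\qquad\text{so that}\qquad
\cW_\lambda=\sum_{u\in W^\mu}g_uK_u . \]
Multiplying $z$ by a character of $\Lambda/\Lambda_0$ changes the Whittaker
functional or the central character, and does not change the $z^\alpha$. All of
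the resulting Whittaker functions vanish at $\varpi^\lambda$ exactly when all the
$K_u(z)$ vanish.

The polynomial $\prod_{\alpha\in\Delta_\mu^+}\alpha$ generates the Springer
representation of a nilpotent orbit $\OO_\mu\subset\fg$, as we recall in
Section~\ref{orbits}. Let $(N,h,N^-)$ be an $\mathfrak{sl}_2$-triple in $\fg$ with
$h$ dominant, and let $\fg_j$ be the $j$-eigenspace of $h$. Define $z_h$ by
$z_h^\nu=v^{\nu(h)/2}$. This is the Satake parameter attached to the triple when
it is viewed as an Arthur parameter.

\begin{theorem}\label{support}
We have $K_u(z_h)\geqslant0$, with strict inequality if and only if $\fg_2$ is
contained in the associated variety of $L_u$. Moreover, $K_u(z_h)\neq0$ for some
$u\in W^\mu$ if and only if $N$ lies in the closure of $\OO_\mu$.
\end{theorem}

If $N$ is principal, $z_h$ is the parameter of a theta representation, and the
condition is that $\Delta_\mu$ be empty. This is the free orbit condition of
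Kazhdan and Patterson~\cite{KP} and Gao~\cite{Gao}. For another example let
$G=SL_r$, with $Q=1$ on coroots. Sort the integers $\lambda_i+r-i$ by their
residues modulo $n$. The sizes of the classes form a partition of $r$. The
condition is that the Jordan type of $N$ be dominated by the transpose of this
partition.

Let us compare these results with other work. Metaplectic Whittaker functions
have combinatorial descriptions by crystals and lattice
models~\cite{BBF,BBBG}. They are also related to quantum groups at roots of
unity, by ideas of Gaitsgory and Lurie~\cite{Gaitsgory} and work of Buciumas and
Patnaik~\cite{BP}. There the space of Whittaker functions plays the role of a
Grothendieck group. Here a single value of the function is a character, for the
classical dual Lie algebra. Gao, Gurevich and Karasiewicz~\cite{GGK} compute
dimensions of Whittaker spaces, and Gao and Wang~\cite{GW} study wavefront sets.
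Theorem~\ref{support} instead decides the vanishing of each individual value.

On the geometric side we owe most to Davis and Vilonen~\cite{DV1,DV2}, whose
vanishing theorem is the source of all the positivity in this paper. The
calculation in Section~\ref{rankone} is a relative of their study of intertwining
functors. It is also close to the Demazure-Lusztig recursion that Koncki and
Weber~\cite{KW} proved for motivic Chern classes with a fractional twist. For
$n=1$ the last formula of Theorem~\ref{local} is a form of the theorem of
Mihalcea and Su. None of these papers considers covering groups.

\section{Preliminaries}\label{prelim}

We treat $v^{1/2}$ as an indeterminate until it has to be specialized. For
$k\in\ZZ$ let $\mathsf{g}_k=-v$ if $n\mid k$, and $\mathsf{g}_k=\gamma_kv^{1/2}$
otherwise. Here the $\gamma_k$ are complex numbers that depend only on $k$ modulo
$n$ and satisfy $\gamma_k\gamma_{-k}=1$. For suitable $\gamma_k$ and $v=q^{-1}$,
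the $\mathsf{g}_k$ are the $n$-th order Gauss sums of the residue field, divided
by $q$. If $\nu\in\Lambda+\rho_0$ and $\alpha=n_aa$, put
\[ g(\nu,\alpha)=\mathsf{g}_{Q(a)\langle\nu,a^\vee\rangle}. \]
For fixed $\alpha$ this depends only on $y=\langle\nu,\alpha^\vee\rangle$ modulo
$\ZZ$. It equals $-v$ if $y\in\ZZ$, and otherwise
$g(\nu,\alpha)g(s_\alpha\nu,\alpha)=v$. Also $g(w\nu,w\alpha)=g(\nu,\alpha)$.

We work with Laurent series in $v^{1/2}$ whose coefficients are finite linear
combinations of symbols $z^\eta$, with $\eta\in\Lambda\otimes\mathbb{Q}$. The
group $W$ acts on the exponents. We say that $f$ has \emph{class} $\nu$ if all
its exponents lie in $\nu-\rho+\Lambda_0$. Let $s=s_\alpha$ be a simple
reflection, let $y=\langle\nu,\alpha^\vee\rangle$, and put
\[ A_\nu=\frac{(1-v)z^{(y-\lceil y\rceil)\alpha}}{1-vz^{-\alpha}},\qquad
C=\frac{z^{-\alpha}-1}{1-vz^{-\alpha}} . \]
For $f$ of class $\nu\in\Lambda+\rho_0$ define
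\begin{equation}\label{star}
s\star f=A_\nu\,s(f)+g(\nu,\alpha)\,C\,s(f).
\end{equation}
The first term has class $\nu$ and the second has class $s\nu$. If $y\in\ZZ$ then
$s\star f=s(f)$. If $y\notin\ZZ$, one checks directly that
\begin{equation}\label{two}
A_\nu\,s(A_\nu)+v\,C\,s(C)=1,\qquad C\,s(A_\nu)+A_{s\nu}\,s(C)=0 .
\end{equation}
It follows that $s\star$ is an involution. It is the Chinta-Gunnells operator in
the form used in~\cite{PP}, conjugated by the monomial $z^{\rho_0-\rho}$. These
involutions generate an action of $W$ \cite{CG,SSV}. Define
\[ \partial_if=\frac{f-z^{-\alpha_i}\,s_i\star f}{1-z^{-\alpha_i}},\qquad
\mathfrak{T}_i=(1-vz^{-\alpha_i})\partial_i-1 . \]
Both families satisfy the braid relations~\cite{CGP}, so $\partial_w$ and
$\mathfrak{T}_w$ are defined for $w\in W$.

The only facts we need from the $p$-adic theory are the following, which are
proved in~\cite{PP} (see also \cite{CO,McN,CGP}). Multiply the values of
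Whittaker functions at $\varpi^\lambda$ by $z^{\rho_0-\rho}$, and remove a power
of $q$ that depends only on $\lambda$. Then the standard Iwahori fixed vectors
give
\[ \cW_{w,\lambda}=\mathfrak{T}_wz^{\mu-\rho}, \]
and the spherical vector gives
\begin{equation}\label{average}
\cW_\lambda=\sum_{w\in W}\cW_{w,\lambda}
=\Pi_v\sum_{x\in W}\frac{x\star z^{\mu-\rho}}{\prod_{\beta>0}(1-z^{-x\beta})},
\qquad \Pi_v=\prod_{\beta>0}(1-vz^{-\beta}).
\end{equation}

Next we recall two classical facts about highest weight modules~\cite{Jantzen}.
The stabilizer of the coset $\mu+\Lambda_0$ in $W$ is $W_\mu$, so the classes
$u\mu$ with $u\in W^\mu$ are distinct. For these $u$, the weight $u\mu$ is regular
and is dominant for its own integral roots, and therefore
\begin{equation}\label{jantzen}
\Pi_1\cdot\ch L_u=\sum_{x\in W_\mu}\det(x)\,z^{ux\mu-\rho}.
\end{equation}

Let $\hat G$ be the simply connected complex group with Lie algebra $\fg$. The
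letters $T$, $B=TU$ and $B^-$ will denote its maximal torus and its positive and
negative Borel subgroups. Their Lie algebras are written in the corresponding
Gothic letters, except that $\fn=\operatorname{Lie}U$. Take $X=\hat G/B^-$. The
line bundle $\cO(\eta)$ has weight $x\eta$ at the fixed point $x$, and the
cotangent weights there are the $-x\beta$ with $\beta>0$. The Schubert variety
$X_w$ is the closure of $B^-wB^-/B^-$. We also need the cells $Y_u=BuB^-/B^-$,
which have codimension $l(u)$.

For a real weight $\nu$ let $\mathcal{D}_\nu$ be the sheaf of twisted
differential operators on $X$, normalized so that it acts on $\cO(\nu-\rho)$ when
$\nu$ is integral. For mixed Hodge modules over $\mathcal{D}_\nu$ we refer
to~\cite{SV,DV1,DV2}. Locally on $X$ they are ordinary complex mixed Hodge
modules, and Saito's theorems~\cite{Saito1,Saito2,Saito3} apply to them. Besides
smooth pullback, exterior product and intermediate extension, we will use these
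facts.
\begin{itemize}
\item[(H1)] Let $\cM$ be the intermediate extension of a unitary local system of
rank one. It is pure, and its Hodge filtration is determined up to a shift by the
underlying $\mathcal{D}$-module. If $F_k\cM$ is zero at the generic point of the
support, then it is zero.
\item[(H2)] For $-1<c<0$, the module $\mathcal{K}_c=\tau^c\CC[\tau,\tau^{-1}]$ on
the affine line is both the $!$-extension and the $*$-extension of its
restriction to $\CC^\times$. Its Hodge filtration is $F_k=\tau^{c-k}\CC[\tau]$
for $k\geqslant0$.
\item[(H3)] The direct image of a pure Hodge module under a projective morphism
is strict for the Hodge filtration. Its cohomology modules are direct sums of
intermediate extensions.
\item[(H4)] (Davis and Vilonen~\cite{DV2}.) If $\nu$ is real and dominant and
$\cM$ is a mixed Hodge module over $\mathcal{D}_\nu$, then $H^i(X,F_k\cM)=0$ for
all $k$ and all $i>0$.
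\end{itemize}

The affine space $Y_u$ carries a unique rank one local system with the twist of
$\mathcal{D}_\mu$. Its intermediate extension is $\cL_u$, and we index the Hodge
filtration so that $F_0$ is the first nonzero step. Since $\mu$ is regular and
dominant, the functor of global sections is an equivalence, and
$\Gamma(X,\cL_u)=L_u$ \cite{BB}. We put $F_kL_u=\Gamma(X,F_k\cL_u)$.

The pullback of $\cL_u$ under the action map $B\times X\to X$ is the exterior
product of $\cL_u$ with a unitary local system of rank one on $B$. Indeed this is
true on the orbit $Y_u$, and intermediate extension commutes with smooth
pullback. It follows that $\mathfrak{b}$, acting through
$\fg\to\mathcal{D}_\mu$, preserves each $F_k\cL_u$. The action of $\mathfrak{t}$,
shifted by the character $u\mu-\rho$, integrates to the adjoint torus. All
characters below refer to this action of $\mathfrak{t}$ by differential
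operators.

If $\cM$ is a Hodge module with such an action and $p$ is a fixed point, we write
\[ \cM|_p=\sum_kv^k\,[\gr_k\cM]|_p, \]
using restriction in equivariant K-theory. The series $\cL_u|_x$ has class
$u\mu$. By (H4) and the fixed point formula,
\begin{equation}\label{AB}
\ch_v\Gamma(X,\cM)=\sum_{x\in W}\frac{\cM|_x}{\prod_{\beta>0}(1-z^{-x\beta})}
\end{equation}
for every such module $\cM$ over $\mathcal{D}_\mu$.

\begin{lemma}\label{finite}
The space $\gr L_u$ is a finitely generated, $U$-equivariant module over
$\CC[\fn]$, graded by weight and by Hodge degree. Its support is the associated
variety of $L_u$. The series $K_u=\Pi_v\ch_vL_u$ is a finite sum, equal to the
alternating sum of the characters of the generators in a finite graded free
resolution of $\gr L_u$.
\end{lemma}

\begin{proof}
By (H4) we have $\gr L_u=\Gamma(X,\gr\cL_u)$. The sheaf $\gr\cL_u$ is coherent on
$T^*X$ and the moment map is proper, so $\gr L_u$ is finitely generated over
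$S(\fg)$. Thus the Hodge filtration is a good filtration. As $\mathfrak{b}$
preserves it, the action factors through $S(\fg/\mathfrak{b})$, which the Killing
form identifies with $\CC[\fn]$. The coordinate dual to the root space
$\fg_\beta$ has character $vz^{-\beta}$. The last assertion follows.
\end{proof}

\section{Hodge Modules on Partial Bott-Samelson Varieties}\label{rankone}

Fix a simple reflection $s=s_\alpha$, with representative $\dot s\in\hat G$. Let
$u\in W^\mu$ and $y=\langle u\mu,\alpha^\vee\rangle$. If $y$ is an integer, then
$u^{-1}\alpha\in\Delta_\mu$, and this root is positive by the definition of
$W^\mu$; so $y>0$. If $y$ is not an integer, then $su\in W^\mu$. We treat the two
cases in turn.

\begin{proposition}\label{integral}
If $y\in\ZZ$, then $\cL_u|_{sx}=s(\cL_u|_x)$ for all $x\in W$.
\end{proposition}

\begin{proof}
The integer $\langle u\mu-\rho,\alpha^\vee\rangle$ is nonnegative, so the action
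on $L_u$ of the $\mathfrak{sl}_2$ attached to $\alpha$ is integrable. Hence $L_u$
is isomorphic to its twist by $\dot s$, and the $\mathcal{D}_\mu$-module $\cL_u$
is isomorphic to its translate by $\dot s$. By (H1) and our normalization, the
isomorphism preserves the Hodge filtration. Translation by $\dot s$ takes the
fixed point $x$ to $sx$ and transforms the action of $\mathfrak{t}$ by $s$.
\end{proof}

\begin{proposition}\label{nonintegral}
If $y\notin\ZZ$ and $su>u$, then for all $x\in W$
\begin{equation}\label{step}
\cL_{su}|_{sx}=C\,s(\cL_u|_x)+A_{su\mu}\,s(\cL_{su}|_x).
\end{equation}
\end{proposition}

\begin{proof}
Write $\cL=\cL_{su}$. We will obtain $\cL_u$ from $\cL$ as a direct image. Let $P$
be the parabolic subgroup generated by $B$ and $\dot s$, and identify $P/B$ with
$\mathbb{P}^1$. Its fixed points are $0=B$ and $\infty=\dot sB$. Cover
$\mathbb{P}^1\times X$ by the two charts
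\[ \phi_\infty(b,p)=\bigl(x_\alpha(b)\dot sB,\ x_\alpha(b)\dot s\,p\bigr),\qquad
\phi_0(\tau,p)=\bigl(x_{-\alpha}(\tau)B,\ x_{-\alpha}(\tau)\,p\bigr), \]
where $b,\tau\in\CC$ and $p\in X$. The functions $b$ and $\tau$ have weights
$-\alpha$ and $\alpha$. Both charts are defined by elements of $\hat G$, so they
respect the twist that is pulled back from~$X$.

Let $\cM^\circ$ be the Hodge module on the first chart that corresponds to
$\cO\boxtimes\cL$. The torus acts diagonally on $\mathbb{P}^1\times X$, and in this
chart its action on the second factor is twisted by $s$. Thus the weights of
$\cM^\circ$ have class $u\mu$, and
\begin{equation}\label{atinfty}
\cM^\circ|_{(\infty,x)}=s(\cL|_{sx}).
\end{equation}

On the overlap, $x_\alpha(b)\dot s=x_{-\alpha}(\tau)\,\kappa(\tau)$, where
$\tau=1/b$ and $\kappa:\CC^\times\to B$ is a morphism. So $\phi_0^*\cM^\circ$ is
the pullback of $\cL$ under $(\tau,p)\mapsto\kappa(\tau)^{-1}p$. By the
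equivariance of $\cL$, this is the exterior product of $\cL$ with a module
$\tau^c\CC[\tau,\tau^{-1}]$ on $\CC^\times$, with $c$ real. The section $\tau^c$
has weight $c\alpha$. Comparing weights gives
$c\alpha+su\mu\equiv u\mu$ modulo $\Lambda_0$, that is, $c\equiv y$ modulo $\ZZ$.
We take $c=y-\lceil y\rceil$, which lies strictly between $-1$ and $0$.

By (H2), the $!$-extension and the $*$-extension of $\cM^\circ$ to
$\mathbb{P}^1\times X$ coincide. Call this pure Hodge module $\cM$. In the second
chart it is $\mathcal{K}_c\boxtimes\cL$. The sheaf $\gr_0\mathcal{K}_c$ is free,
with a generator of weight $c\alpha$. For $k\geqslant1$, $\gr_k\mathcal{K}_c$ is a
skyscraper sheaf of weight $(c-k)\alpha$. Hence
\[ \mathcal{K}_c|_0=z^{c\alpha}\Bigl(1+(1-z^\alpha)\sum_{k\geqslant1}v^kz^{-k\alpha}\Bigr)
=\frac{(1-v)z^{c\alpha}}{1-vz^{-\alpha}}=A_{u\mu}, \]
and therefore
\begin{equation}\label{atzero}
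\cM|_{(0,x)}=A_{u\mu}\,\cL|_x .
\end{equation}

Let $\cN$ be the direct image of $\cM$ under the projection
$\pi:\mathbb{P}^1\times X\to X$. It is both the $!$-direct image and the
$*$-direct image of $\cM^\circ$ under an affine morphism. By Artin's vanishing
theorem it is concentrated in degree zero. By (H3) it is pure, and we may index
its Hodge filtration so that
\[ \gr_k\cN=R\pi_*\bigl[\gr_{k-1}\cM\longrightarrow\Omega^1_{\mathbb{P}^1}\otimes\gr_k\cM\bigr], \]
with the second term in degree zero. Vector fields on $\mathbb{P}^1$ act on the
relative de Rham complex by operators homotopic to zero. So the diagonal action of
$\mathfrak{t}$ on $\cM$ induces the action on $\cN$ through $\mathcal{D}_\mu$. We
apply the fixed point formula on $\mathbb{P}^1$. The points $0$ and $\infty$
contribute the factors
\[ \frac{z^\alpha-v}{1-z^\alpha}=\frac1C,\qquad
\frac{z^{-\alpha}-v}{1-z^{-\alpha}}=\frac1{s(C)} . \]
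With (\ref{atinfty}) and (\ref{atzero}) this gives
\begin{equation}\label{push}
\cN|_x=\frac{s(\cL|_{sx})}{s(C)}+\frac{A_{u\mu}}{C}\,\cL|_x .
\end{equation}

We claim that $\cN=\cL_u$ as filtered modules. The support of $\cM$ is the partial
Bott-Samelson variety $P\times^B\overline{Y}_{su}$. The projection maps it onto
$\overline{Y}_u$, and is an isomorphism over $Y_u$. Near $Y_u$, therefore, $\cN$
is the direct image of a rank one local system on $Y_u$. The first nonzero step of
its filtration is $\pi_*(\Omega^1_{\mathbb{P}^1}\otimes F_0\cM)$, which has
index~$0$. By (H3), $\cL_u$ is a direct summand of $\cN$, with our normalization
of the filtration.

To see that there is no other summand, we compare characters. Summing
(\ref{push}) over $x$ as in (\ref{AB}), and multiplying by $\Pi_v$, we get
\[ \Pi_v\ch_v\Gamma(X,\cN)=\frac{1-vz^{-\alpha}}{z^\alpha-1}\,s(K_{su})
+\frac{(1-v)z^{c\alpha}}{z^{-\alpha}-1}\,K_{su}. \]
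By Lemma~\ref{finite} the right side involves finitely many powers of $v$. On the
left side each power of $v$ has a finite sum as its coefficient. So both sides are
finite sums, $\Gamma(X,\cN)$ has finite-dimensional weight spaces, and we may set
$v=1$. Using (\ref{jantzen}) twice,
\[ \Pi_1\ch\Gamma(X,\cN)=z^{-\alpha}\,s\Bigl(\sum_{x\in W_\mu}\det(x)z^{sux\mu-\rho}\Bigr)
=\Pi_1\ch L_u . \]
The complement of $\cL_u$ in $\cN$ thus has no global sections, and so it is zero.
This proves the claim.

Now apply $s$ to (\ref{push}) and multiply by $C$. The result is
\[ C\,s(\cL_u|_x)=\cL|_{sx}+\frac{C\,s(A_{u\mu})}{s(C)}\,s(\cL|_x), \]
which is (\ref{step}) by the second identity in (\ref{two}).
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{positive} and \ref{local}}

We begin with (\ref{fixed}). The fixed point $1$ lies in the open cell $Y_1$, and
in the closure of no other cell. On $Y_1$ the module $\cL_1$ is a free
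$\cO$-module generated by the highest weight vector, and its filtration has one
step. Hence $\mathbb{L}_\lambda|_1=z^{\mu-\rho}$. It remains to show, for each
simple reflection $s=s_\alpha$ and each $x$, that
\begin{equation}\label{invariant}
s\star(\mathbb{L}_\lambda|_x)=\mathbb{L}_\lambda|_{sx}.
\end{equation}

We divide $W^\mu$ into the elements $u$ for which
$\langle u\mu,\alpha^\vee\rangle$ is an integer, and the remaining pairs
$\{u,su\}$. For an element of the first kind, $s\star$ acts on the class $u\mu$ as
$s$ does. Its term in $\mathbb{L}_\lambda$ therefore satisfies (\ref{invariant}),
by Proposition~\ref{integral}.

Consider a pair, with $su>u$, and let $g=g(u\mu,\alpha)$. The inversions of $su$
are those of $u$ together with $u^{-1}\alpha$, so $g_{su}=g\,g_u$. The pair
contributes $g_u\Phi_x$ to $\mathbb{L}_\lambda|_x$, where
\[ \Phi_x=\cL_u|_x+g\,\cL_{su}|_x . \]
Let $E_x=s\star\Phi_x-\Phi_{sx}$. By (\ref{star}), the part of $E_x$ of class
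$su\mu$ is
\[ g\,C\,s(\cL_u|_x)+g\,A_{su\mu}\,s(\cL_{su}|_x)-g\,\cL_{su}|_{sx}, \]
and this is zero by Proposition~\ref{nonintegral}. So every $E_x$ has class
$u\mu$. Since $s\star$ is an involution, $s\star E_x=-E_{sx}$ also has class
$u\mu$. But its part of class $su\mu$ is $g\,C\,s(E_x)$. Therefore $E_x=0$. This
proves (\ref{invariant}), and with it (\ref{fixed}).

Substituting (\ref{fixed}) in (\ref{average}) and applying (\ref{AB}) to each
$\cL_u$ gives Theorem~\ref{main}.

In Theorem~\ref{positive}, the polynomial in question is
$\sum_kv^k\dim(\gr_kL_u)_\nu$. Its value at $v=1$ is the multiplicity of the
weight $\nu$ in $L_u$, which is given by (\ref{jantzen}). This proves
Theorem~\ref{positive}.

To finish Theorem~\ref{local}, write
\[ \partial_i=\frac1{1-z^{-\alpha_i}}+\frac1{1-z^{\alpha_i}}\,s_i\star,\qquad
\mathfrak{T}_i=\frac{(1-v)z^{-\alpha_i}}{1-z^{-\alpha_i}}
+\frac{1-vz^{-\alpha_i}}{1-z^{\alpha_i}}\,s_i\star . \]
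Let $\mathfrak{w}=(s_{i_1},\dots,s_{i_d})$. If we expand $\partial_w$ or
$\mathfrak{T}_w$, we get one term for each subword of $\mathfrak{w}$. The subwords
also index the fixed points of $Z_{\mathfrak{w}}$. Fix a subword, with product
$x$. Let $\sigma_k$ be the product of the letters kept before position $k$, and
put $\beta_k=\sigma_k\alpha_{i_k}$.

If the $k$-th letter is omitted, the fixed point lies on the $k$-th component of
$D$, with normal weight $\beta_k$. The corresponding weight of
$T_{Z_{\mathfrak{w}}}(-\log D)$ is zero, and $\cO(-D)$ contributes $z^{-\beta_k}$.
If the letter is kept, the corresponding weight of both $T_{Z_{\mathfrak{w}}}$ and
$T_{Z_{\mathfrak{w}}}(-\log D)$ is $-\beta_k$. So in the fixed point formula for
the Euler characteristic in the last formula of the theorem, position $k$
contributes
\[ \frac{(1-v)z^{-\beta_k}}{1-z^{-\beta_k}}\qquad\text{or}\qquad
\frac{1-vz^{-\beta_k}}{1-z^{\beta_k}} \]
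in the two cases. The class $\mathbb{L}_\lambda$ contributes
$x\star z^{\mu-\rho}$. The product of these factors is the term of
$\mathfrak{T}_wz^{\mu-\rho}$ belonging to the subword. In the same way
$\partial_wz^{\mu-\rho}=\chi(Z_{\mathfrak{w}},\mathbb{L}_\lambda)$. This equals
$\chi(X_w,\mathbb{L}_\lambda)$ because $X_w$ has rational singularities.\qed

\section{Demazure Modules}

In this section we prove Theorem~\ref{demazure}. Its hypothesis says that
$\mu-\rho$ is dominant. We use the following properties of Schubert
varieties~\cite{BK}. They have rational singularities. Unions of Schubert
varieties have reduced intersections. If $\mathcal{I}_w=\cO_{X_w}(-\partial X_w)$
is the ideal of the boundary, then
$\omega_{X_w}\cong\mathcal{I}_w\otimes\cO(-\rho)$.

\begin{proposition}\label{atoms}
Assume that $\mu-\rho$ is dominant. For all $i>0$,
\[ \mathcal{T}\!or_i(\gr_k\cL_u,\mathcal{I}_w)=0,\qquad
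H^i(X,\gr_k\cL_u\otimes\mathcal{I}_w)=0 . \]
\end{proposition}

\begin{proof}
The first nonzero Hodge piece of the intersection cohomology module of $X_w$ is
$\omega_{X_w}\otimes\omega_X^{-1}$, by~\cite{Saito3} and the rationality of the
singularities. Let $\cN$ be the tensor product of this module with $\cO(-\rho)$.
It is a Hodge module over $\mathcal{D}_0$. Since $\omega_X=\cO(-2\rho)$, its first
Hodge piece is $\mathcal{I}_w$.

The moment map sends the characteristic varieties of $\cL_u$ and $\cN$ into $\fn$
and $\fn^-$ respectively, so they meet only in the zero section. Hence the
diagonal of $X\times X$ is noncharacteristic for $\cL_u\boxtimes\cN$. The
restriction of a Hodge module to a noncharacteristic submanifold is a Hodge
module. Its associated graded sheaf is the restriction of the associated graded
sheaf, and there are no higher Tor sheaves (see~\cite{Saito1,Saito2}). Thus the
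Tor sheaves in the proposition vanish, and $\cL_u\otimes\cN$ is a Hodge module
over $\mathcal{D}_{\mu-\rho}$ with
\[ \gr(\cL_u\otimes\cN)=\bigoplus_{k,j}\gr_k\cL_u\otimes\gr_j\cN \]
as $\cO_X$-modules. By (H4) this sheaf has no higher cohomology, and
$\gr_k\cL_u\otimes\mathcal{I}_w$ is one of its direct summands.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{demazure}]
List the elements of $W$ in an order refining the Bruhat order, with the elements
$\leqslant w$ first. Adjoin the Schubert varieties one at a time in this order. We
see that both $\cO_{X_w}$ and the ideal of $X_w$ in $\cO_X$ have filtrations whose
quotients are sheaves $\mathcal{I}_{w'}$. By Proposition~\ref{atoms}, these
filtrations remain exact after tensoring with $\gr_k\cL_u$, and the tensor
products have no higher cohomology. The same then holds with $F_k\cL_u$ in place
of $\gr_k\cL_u$.

The vanishing for $\cO_{X_w}$ is the first assertion of the theorem. The vanishing
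for the ideal of $X_w$ shows that sections extend. It also follows that
$\gr_kL_{u,w}=H^0(X_w,\gr_k\cL_u|_{X_w})$, and that the character of this space is
the Euler characteristic of $[\gr_k\cL_u]$ on $X_w$. The character formula now
follows from Theorem~\ref{local}.
\end{proof}

\section{Nilpotent Orbits}\label{orbits}

We will use the following results on a nilpotent orbit $\OO\subset\fg$. The
variety $\OO\cap\fn$ has pure dimension $\frac12\dim\OO$ \cite{Spaltenstein}. The
closures of its components are the \emph{orbital varieties} of $\OO$. Their
$T$-equivariant classes in $\fn$ are polynomials on $\mathfrak{t}$. These
polynomials form a basis of an irreducible representation $E(\OO)$ of $W$, the
Springer representation, and different orbits give inequivalent
representations~\cite{Joseph1,Hotta}. Finally, let $L$ be an irreducible highest
weight module. There is an orbit $\OO$ such that the associated variety
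$\mathcal{V}(L)$ lies in $\overline{\OO}\cap\fn$ and has dimension
$\frac12\dim\OO$ \cite{Joseph2,BoBr}.

The first lemma is presumably well known, but the proof is short.

\begin{lemma}\label{closure}
The union $\mathcal{V}$ of the orbital varieties of $\OO$ is
$\overline{\OO}\cap\fn$.
\end{lemma}

\begin{proof}
Let $d=\frac12\dim\OO$. An irreducible closed subset of $\overline{\OO}\cap\fn$ of
dimension $\geqslant d$ is an orbital variety of $\OO$, since smaller orbits meet
$\fn$ in smaller dimension. Let $P\supset B$ be the minimal parabolic subgroup
for a simple root $\alpha$. Its nilradical $\fn_P$ is a hyperplane in $\fn$. Each
component $V$ of $\mathcal{V}\cap\fn_P$ is $B$-stable, of dimension
$\geqslant d-1$. The set $PV$ is closed and irreducible. It either equals $V$ or
has dimension $\geqslant d$, and in both cases it lies in $\mathcal{V}$. Thus
$\mathcal{V}\cap\fn_P$ is $P$-stable.

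Now let $\xi\in\overline{\OO}\cap\fn$. Since $\hat G\mathcal{V}$ is closed and
contains $\OO$, it contains $\xi$. By the Bruhat decomposition we may assume that
$\xi=\dot w\xi'$ with $\xi'\in\mathcal{V}$. If $w\neq1$, choose a simple root
$\alpha$ with $w\alpha<0$. As $\dot w\xi'\in\fn$, we have $\xi'\in\fn_P$, and so
$\dot s_\alpha\xi'\in\mathcal{V}$. Replace $w$ by $ws_\alpha$. By induction on the
length, $\xi\in\mathcal{V}$.
\end{proof}

\begin{proposition}\label{union}
There is a unique orbit $\OO_\mu$ such that $E(\OO_\mu)$ contains
$\prod_{\beta\in\Delta_\mu^+}\beta$. We have
\[ \bigcup_{u\in W^\mu}\mathcal{V}(L_u)=\overline{\OO}_\mu\cap\fn . \]
\end{proposition}

\begin{proof}
Set $v=1$ in $K_u$ and expand in a power series on $\mathfrak{t}$. By
Lemma~\ref{finite}, the term of lowest degree is the equivariant class of the
cycle of $\gr L_u$. This is a positive combination of the classes of the
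components of $\mathcal{V}(L_u)$ of largest dimension, which are orbital varieties
of some orbit $\OO$. On the other hand, by (\ref{jantzen}) and the argument for
Weyl's dimension formula, the term of lowest degree is a positive multiple of
\[ p_u=\prod_{\beta\in\Delta_\mu^+}u\beta . \]
So $p_u\in E(\OO)$. The $p_u$ are conjugate under $W$. Hence $\OO$ does not depend
on $u$, and it is the required orbit $\OO_\mu$.

The span of the $p_u$ is stable under $W$, because $W_\mu$ acts on $p_1$ by signs.
It is therefore all of $E(\OO_\mu)$. Since the classes of the orbital varieties
are linearly independent, each of them must occur in some $p_u$. So every orbital
variety of $\OO_\mu$ lies in some $\mathcal{V}(L_u)$, and Lemma~\ref{closure}
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
Here $v$ is a real number with $0<v<1$. Let $M=\gr L_u$. Give a vector of weight
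$\eta$ and Hodge degree $k$ the degree $k+\eta(h)/2$, so that its character at
$z_h$ is $v$ raised to its degree. The coordinate on $\fn$ dual to $\fg_\beta$ has
degree $1-\beta(h)/2$. As $h$ is dominant, we have
\[ \fn=\mathfrak{m}\oplus\fg_2\oplus\fg_{\geqslant3},\qquad
\mathfrak{m}=\fn\cap(\fg_0\oplus\fg_1). \]
The coordinates on $\mathfrak{m}$ have positive degree, and those on $\fg_2$ have
degree zero. Let $\Bbbk$ be the function field of $\fg_2$, and let
$R=\Bbbk[\mathfrak{m}]$. This is a positively graded polynomial ring over $\Bbbk$.
Restriction to $S=\mathfrak{m}\oplus\fg_2$ makes it a graded algebra over
$\CC[\fn]$.

We claim that $\operatorname{Tor}_i^{\CC[\fn]}(M,R)=0$ for $i>0$. A general element
$N'$ of $\fg_2$ is conjugate to $N$ under the centralizer of $h$, so
$[\fg_{\geqslant1},N']=\fg_{\geqslant3}$. The action map $U\times S\to\fn$ is
therefore smooth at $(1,N')$. Since $M$ is $U$-equivariant, its derived pullback
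under this map is the pullback from $S$ of $M\otimes^L\cO_S$. By flatness,
$M\otimes^L\cO_S$ has no higher homology near $N'$. Thus the Tor modules vanish
after localization at the maximal graded ideal of $R$. They are finitely generated
and graded, so they are zero.

Take a finite graded free resolution of $M$ and tensor it with $R$. By the claim
we obtain a free resolution of $M\otimes R$, with generators in the same degrees.
By Lemma~\ref{finite},
\begin{equation}\label{slice}
K_u(z_h)=\prod_{\beta>0,\ \beta(h)\leqslant1}\bigl(1-v^{1-\beta(h)/2}\bigr)\
\sum_dv^d\dim_{\Bbbk}(M\otimes R)_d .
\end{equation}
The series converges because $R$ is positively graded and $v<1$. So
$K_u(z_h)\geqslant0$, with equality if and only if $M\otimes R=0$. By Nakayama's
lemma, this happens if and only if the generic point of $\fg_2$ is not in the
support of $M$. This proves the first assertion.

Since $\fg_2$ is irreducible, it lies in one of the $\mathcal{V}(L_u)$ if and only
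if it lies in their union. By Proposition~\ref{union} this means that
$\fg_2\subseteq\overline{\OO}_\mu$, which is equivalent to
$N\in\overline{\OO}_\mu$.
\end{proof}

\section{Complements}

One direction of Theorem~\ref{support} holds for every Satake parameter.

\begin{proposition}
Let $z\in T$. If the sum of the root spaces $\fg_\beta$ with $\beta>0$ and
$z^\beta=v$ is not contained in $\overline{\OO}_\mu$, then $K_u(z)=0$ for all
$u\in W^\mu$.
\end{proposition}

\begin{proof}
Choose $\xi$ in this sum and outside $\overline{\OO}_\mu$. It is a fixed point for
the action of $(z,v)$ on $\fn$. The fiber at $\xi$ of a graded free resolution of
$\gr L_u$ is exact, because $\xi$ is not in the support. The alternating sum of
the traces of $(z,v)$ on this fiber is $K_u(z)$.
\end{proof}

When $n=1$ the orbit $\OO_\mu$ is zero, and the proposition accounts for the
factors $1-vz^{-\beta}$ in the Casselman-Shalika formula.

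As an example take the double cover of $SL_3$, with $\lambda=0$. Here
$\Delta_\mu^+=\{\alpha_1+\alpha_2\}$ and $W^\mu=\{1,s_1,s_2\}$. Put
$t_i=vz^{-\alpha_i}$. Then
\[ K_1=z^{\mu-\rho}(1-t_1t_2),\qquad K_{s_1}=z^{s_1\mu-\rho}(1-t_2),\qquad
K_{s_2}=z^{s_2\mu-\rho}(1-t_1). \]
The orbit $\OO_\mu$ is the minimal one, and its two orbital varieties are
hyperplanes in $\fn$. The modules $\gr L_{s_1}$ and $\gr L_{s_2}$ have the
characters of the coordinate rings of these hyperplanes, and $\gr L_1$ has that of
their union. Let $x_i=\mathsf{g}_1z^{-\alpha_i/2}$, so that $x_i^2=t_i$.
Theorem~\ref{main} becomes
\[ z^{\rho-\mu}\,\cW_0=1+x_1+x_2-x_1x_2^2-x_1^2x_2-x_1^2x_2^2, \]
which is the familiar $p$-part of the quadratic multiple Dirichlet series of
type~$A_2$.

The proof of (\ref{invariant}) used only that each $s\star$ is an involution. It
therefore gives another proof of the braid relations for the Chinta-Gunnells
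action, since every class contains some $\lambda+\rho_0$ with $\lambda$ dominant.
Theorem~\ref{main} can also be read from right to left. Any explicit formula for
$\cW_\lambda$, such as the sum over Gelfand-Tsetlin patterns in~\cite{BBF},
computes the dimensions of the Hodge filtration on each weight space of $L_u$.

Finally, the hypothesis of Proposition~\ref{atoms} cannot simply be dropped. Take
$G=SL_3$ with $Q=1$ on coroots, $n\geqslant3$ and $\lambda=0$. Then $L_1$ is a
Verma module, and a calculation with (\ref{star}) shows that the weight
$\mu-\rho-\alpha_1-\alpha_2$ has multiplicity $-1$ in
$\chi(X,\gr_1\cL_1\otimes\mathcal{I}_{w_0})$, where $w_0$ is the long element. We
do not know whether Theorem~\ref{demazure} itself remains true for all
dominant~$\lambda$. The other four theorems do not use this hypothesis.

\begin{thebibliography}{99}

\bibitem{BB} A.~Beilinson and J.~Bernstein. Localisation de $\mathfrak{g}$-modules.
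\emph{C. R. Acad. Sci. Paris} 292 (1981), 15--18.

\bibitem{BoBr} W.~Borho and J.-L.~Brylinski. Differential operators on homogeneous
spaces III. \emph{Invent. Math.} 80 (1985), 1--68.

\bibitem{BK} M.~Brion and S.~Kumar. \emph{Frobenius Splitting Methods in Geometry
and Representation Theory}. Birkh\"auser, 2005.

\bibitem{BBBG} B.~Brubaker, V.~Buciumas, D.~Bump and H.~Gustafsson. Metaplectic
Iwahori Whittaker functions and supersymmetric lattice models. arXiv:2012.15778.

\bibitem{BBF} B.~Brubaker, D.~Bump and S.~Friedberg. Weyl group multiple Dirichlet
series, Eisenstein series and crystal bases. \emph{Ann. of Math.} 173 (2011),
1081--1120.

\bibitem{BBL} B.~Brubaker, D.~Bump and A.~Licata. Whittaker functions and Demazure
operators. \emph{J. Number Theory} 146 (2015), 41--68.

\bibitem{BP} V.~Buciumas and M.~Patnaik. Metaplectic covers of $p$-adic groups and
quantum groups at roots of unity. arXiv:2211.03724.

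\bibitem{CS} W.~Casselman and J.~Shalika. The unramified principal series of
$p$-adic groups II. \emph{Compositio Math.} 41 (1980), 207--231.

\bibitem{CG} G.~Chinta and P.~Gunnells. Constructing Weyl group multiple Dirichlet
series. \emph{J. Amer. Math. Soc.} 23 (2010), 189--215.

\bibitem{CGP} G.~Chinta, P.~Gunnells and A.~Pusk\'as. Metaplectic Demazure
operators and Whittaker functions. \emph{Indiana Univ. Math. J.} 66 (2017),
1045--1064.

\bibitem{CO} G.~Chinta and O.~Offen. A metaplectic Casselman-Shalika formula for
$GL_r$. \emph{Amer. J. Math.} 135 (2013), 403--441.

\bibitem{DV1} D.~Davis and K.~Vilonen. Mixed Hodge modules and real groups.
arXiv:2202.08797.

\bibitem{DV2} D.~Davis and K.~Vilonen. Unitary representations of real groups and
localization theory for Hodge modules. arXiv:2309.13215.

\bibitem{Gaitsgory} D.~Gaitsgory. Twisted Whittaker model and factorizable sheaves.
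\emph{Selecta Math.} 13 (2008), 617--659.

\bibitem{Gao} F.~Gao. Distinguished theta representations for certain covering
groups. \emph{Pacific J. Math.} 290 (2017), 333--379.

\bibitem{GGK} F.~Gao, N.~Gurevich and E.~Karasiewicz. Genuine pro-$p$
Iwahori-Hecke algebras, Gelfand-Graev representations, and some applications.
arXiv:2204.13053.

\bibitem{GW} F.~Gao and R.~Wang. Geometric wavefront sets of genuine
Iwahori-spherical representations. arXiv:2601.15670.

\bibitem{Hotta} R.~Hotta. On Joseph's construction of Weyl group representations.
\emph{T\^ohoku Math. J.} 36 (1984), 49--74.

\bibitem{Jantzen} J.~C.~Jantzen. \emph{Moduln mit einem h\"ochsten Gewicht}.
Lecture Notes in Math. 750, Springer, 1979.

\bibitem{Joseph1} A.~Joseph. On the variety of a highest weight module.
\emph{J. Algebra} 88 (1984), 238--278.

\bibitem{Joseph2} A.~Joseph. On the associated variety of a primitive ideal.
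\emph{J. Algebra} 93 (1985), 509--523.

\bibitem{KP} D.~Kazhdan and S.~Patterson. Metaplectic forms.
\emph{Publ. Math. IHES} 59 (1984), 35--142.

\bibitem{KW} J.~Koncki and A.~Weber. Hecke algebra action on twisted motivic Chern
classes and K-theoretic stable envelopes. arXiv:2301.12746.

\bibitem{McN} P.~McNamara. The metaplectic Casselman-Shalika formula.
\emph{Trans. Amer. Math. Soc.} 368 (2016), 2913--2937.

\bibitem{MS} L.~Mihalcea and C.~Su. Whittaker functions from motivic Chern classes.
With an appendix joint with D.~Anderson. arXiv:1910.14065.

\bibitem{PP} M.~Patnaik and A.~Pusk\'as. On Iwahori-Whittaker functions for
metaplectic groups. \emph{Adv. Math.} 313 (2017), 875--914.

\bibitem{SSV} S.~Sahi, J.~Stokman and V.~Venkateswaran. Metaplectic
representations of Hecke algebras, Weyl group actions, and associated polynomials.
\emph{Selecta Math.} 27 (2021).

\bibitem{Saito1} M.~Saito. Modules de Hodge polarisables.
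\emph{Publ. RIMS} 24 (1988), 849--995.

\bibitem{Saito2} M.~Saito. Mixed Hodge modules. \emph{Publ. RIMS} 26 (1990),
221--333.

\bibitem{Saito3} M.~Saito. On Koll\'ar's conjecture. \emph{Proc. Sympos. Pure
Math.} 52, Part 2 (1991), 509--517.

\bibitem{SV} W.~Schmid and K.~Vilonen. Hodge theory and unitary representations of
reductive Lie groups. In \emph{Frontiers of Mathematical Sciences}, International
Press, 2011, 397--420.

\bibitem{Spaltenstein} N.~Spaltenstein. On the fixed point set of a unipotent
element on the variety of Borel subgroups. \emph{Topology} 16 (1977), 203--204.

\end{thebibliography}

\end{document}
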